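\documentclass[oneside,11pt]{amsart}
\usepackage[a4paper,width=170mm,top=27mm,bottom=27mm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\vare}{\varepsilon}
\newcommand{\pt}{\partial}
\numberwithin{equation}{section}

\begin{document}

\title[Weak solutions of the mass-critical NLS]
{The sharp uniqueness threshold for weak solutions of the mass-critical nonlinear Schr\"odinger equation in dimensions $d\ge5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the focusing mass-critical nonlinear Schr\"odinger equation (NLS) in dimensions $d\ge5$, Tao proved that a radial weak solution in $L^\infty_tL^2_x$ can leave the Strichartz class only at a time where its mass has a defect of some fixed small size. He conjectured that the optimal size is the mass $M(Q)$ of the ground state. We prove this conjecture, without any symmetry assumption. It follows that every $L^2$ datum has exactly one forward global weak solution with non-increasing mass. In the defocusing case we show that every distributional solution with finite mass at each time is the global Strichartz solution. The main difficulty is that a weak solution has neither continuity in $L^2$ nor any integrability beyond $L^2$. We gain integrability from a double Duhamel integral whose diagonal singularity is removed by the mass bound, and we obtain the sharp constant from a Baire category argument on the set of singular times.
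\end{abstract}

\maketitle

\section{Introduction}
We consider the uniqueness problem for the mass-critical nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
(i\pt_t+\Delta)u=\mu|u|^{4/d}u,\qquad \mu=\pm1,
\end{equation}
on $\R^d$ with $d\ge5$. The rescaling $u(t,x)\mapsto\lambda^{d/2}u(\lambda^2t,\lambda x)$ changes neither the equation nor the mass $M(u(t))=\|u(t)\|_{L^2}^2$. For every datum in $L^2(\R^d)$, Cazenave and Weissler \cite{CW} constructed a local solution in $C_tL^2_x\cap L^{2(d+2)/d}_{t,x}$. A solution which lies in this space on each compact subinterval of its domain will be called a \textit{Strichartz solution}. By the theorems of Dodson \cite{Dod1,Dod2}, Strichartz solutions are global if $\mu=1$, and also if $\mu=-1$ and the mass is less than $M(Q)$. Here $Q$ is the ground state, that is, the positive radial decaying solution of $\Delta Q+Q^{1+4/d}=Q$.

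The equation is meaningful in a much larger class. We call $u$ a \textit{finite-mass solution} on an interval $I$ if
\begin{itemize}
\item $u\in L^{1+4/d}_{\rm loc}(I\times\R^d)$ solves \eqref{nls} in the sense of distributions,
\item $t\mapsto u(t)$ is continuous from $I$ to $\mathcal D'(\R^d)$, and
\item $M(u(t))<\infty$ for every $t\in I$.
\end{itemize}
The second requirement only selects a representative, because the equation makes $t\mapsto\langle u(t),\varphi\rangle$ locally absolutely continuous for each test function $\varphi$. We do not ask that the mass be continuous, or even locally bounded. The class contains the usual \textit{weak solutions}, which are the distributional solutions in $L^\infty_{t,\rm loc}L^2_x$.

Weak solutions are what compactness arguments produce, and they continue a focusing solution past its blow-up time. In this generality uniqueness fails. For $\mu=-1$, the function
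\begin{equation}\label{example}
u(t,x)=t^{-d/2}e^{-i/t}e^{i|x|^2/(4t)}Q(x/t)\quad (t>0),\qquad u(t,x)=0\quad(t\le0),
\end{equation}
is a weak solution whose mass jumps from $0$ to $M(Q)$; see \cite[Example 1.12]{Tao09}.\footnote{We follow the numbering of the arXiv version of \cite{Tao09}.} One would like to know whether a smaller jump can occur, and whether anything of this kind can happen when $\mu=1$.

Uniqueness without auxiliary space-time norms was studied in $H^s(\R^d)$ by Kato \cite{Kato}, and subsequently in \cite{FT,Rogers,WT,HF}. These works use the integrability supplied by Sobolev embedding and do not reach \eqref{nls} in $L^2$. For bounded-energy weak solutions of the defocusing energy-critical NLS in dimensions three and four, uniqueness was recently proved by Chen, Holmer and Shen \cite{CHS}. They combine a criterion involving a small energy defect with the global theory of strong solutions.

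The work closest to ours is that of Tao \cite{Tao09}, which treats $\mu=-1$. He showed that each datum has a unique global \textit{semi-Strichartz solution}. In forward time, this is a weak solution which is a Strichartz solution on a right neighborhood of every time, and its mass is non-increasing \cite[Thm. 1.18]{Tao09}. For $d\ge5$ he also proved that a \emph{radial} weak solution is a Strichartz solution provided that
\begin{equation}\label{taocond}
\limsup_{t\to t_0}M(u(t))\le M(u(t_0))+\vare_d\qquad\text{for every }t_0,
\end{equation}
where $\vare_d>0$ is a small constant \cite[Thm. 1.27]{Tao09}. In particular, radial weak solutions of mass less than $\vare_d$ are unique. In \cite[Remark 1.29]{Tao09} he conjectured that $\vare_d$ can be raised to $M(Q)$, which by \eqref{example} is the limit of weak uniqueness. This was left open even for radial solutions.

There are two obstacles. First, the mass bound only places the nonlinearity in $L^\infty_tL^{2d/(d+4)}_x$. On this space the dispersive estimate has the non-integrable singularity $|t|^{-2}$, so Duhamel's formula gives no extra integrability. Tao obtains a gain from the decomposition of radial waves into incoming and outgoing parts, which is not available without symmetry. Second, any perturbative argument requires the oscillation of $u$ in $L^2$ to be small, whereas the conjecture concerns oscillations of size up to $\|Q\|_{L^2}$.

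Our main result proves the conjecture without symmetry and settles the defocusing problem.

\begin{theorem}\label{main}
Let $d\ge5$ and let $u$ be a finite-mass solution of \eqref{nls} on an interval $I$.
\begin{itemize}
\item[(i)] If $\mu=1$, then $u$ is a Strichartz solution on $I$.
\item[(ii)] If $\mu=-1$ and $M(u(t))<M(Q)$ for every $t\in I$, then $u$ is a Strichartz solution on $I$.
\item[(iii)] If $\mu=-1$, $t_0\in I$ and
\begin{equation}\label{defect}
\limsup_{I\ni t\to t_0}M(u(t))<M(u(t_0))+M(Q),
\end{equation}
then $u$ is a Strichartz solution on a neighborhood of $t_0$ in $I$.
\end{itemize}
\end{theorem}

In cases (i) and (ii), the solution is therefore determined by its value at any one time, conserves mass and extends globally. By \eqref{example}, neither of the strict inequalities in (ii) and (iii) can be made non-strict. Part (iii) has no restriction on the size of $u$, and $t_0$ may be an endpoint of $I$. This gives a selection principle for the continuation past blow-up.

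\begin{corollary}\label{entropy}
Let $d\ge5$, $\mu=-1$ and $u_0\in L^2(\R^d)$. There is exactly one finite-mass solution on $[0,\infty)$ with $u(0)=u_0$ and
\begin{equation}\label{right}
\limsup_{t\downarrow t_0}M(u(t))<M(u(t_0))+M(Q)\qquad\text{for every }t_0\ge0,
\end{equation}
namely the semi-Strichartz solution. In particular, it is the only finite-mass solution with this datum whose mass is non-increasing. It is a Strichartz solution away from at most $M(u_0)/M(Q)$ times.
\end{corollary}

The range $d\ge5$ is that of \cite[Thm. 1.27]{Tao09} and of the conjecture. Our method does not apply when $d=4$, and we make no claim in that dimension.

The proof has a linear and a nonlinear part. In the linear part we consider $w\in L^\infty_tL^2_x$ on $[0,T]$ such that $F=(i\pt_t+\Delta)w$ satisfies $|F|\le V|w|$, with $V$ small in $L^\infty_tL^{d/2}_x$. Write $S(t)=e^{it\Delta}$ and $\phi(t)=S(-t)w(t)$. Up to boundary terms, the squared $L^2_{t,x}$-norm of the part of $\phi$ with time frequency $2^j$ is a double Duhamel integral
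\[
\int_0^T\!\!\int_0^T k_j(s-s')\,\langle S(-s)F(s),S(-s')F(s')\rangle\,ds\,ds'
\]
with a smooth even kernel $k_j$. The dispersive bound for the inner product is not integrable at $s=s'$. However, if $k_j$ is replaced by the constant $k_j(0)$, the integral equals $k_j(0)\|\phi(T)-\phi(0)\|_{L^2}^2$, and this is controlled by the mass. The remaining kernel $k_j-k_j(0)$ vanishes to second order, so it can absorb a singularity $|s-s'|^{-5/2}$. The dispersive estimate offers this rate exactly when $d\ge5$. Since $5/2$ exceeds the scale-invariant rate $2$, the interactions between the time frequencies of $\phi$ and the level sets of $V$ decay geometrically. We deduce that $w\in L^2_tL^r_x$ for an exponent $r$ large enough that an exotic Strichartz estimate gives uniqueness.

Pairing two Duhamel integrals to exploit dispersion is a well-known device; see \cite{CKSTT,Tao07}. The gain used here is also related to the theorem of Goldberg \cite{Goldberg}, who obtains $L^2$ solutions of the Helmholtz equation from $L^p$ data whose Fourier transform vanishes on the sphere. In our setting the mass bound controls the corresponding trace on the paraboloid.

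In the nonlinear part we show that a finite-mass solution on a compact interval is a Strichartz solution as soon as each of its time slices generates a Strichartz solution on the whole interval. As in the classical uniqueness theory of trigonometric series, we apply Baire's theorem to the closed set of singular times. This produces a singular time near which $u$ has small oscillation in $L^2$, contradicting the linear theory. The small constant of the linear theory thus disappears from the final statement, and only the threshold for global existence remains. To reach that threshold in part (iii) we split off the weak limit $u(t_0)$ and apply the global theory to the remainder, following the approach to mass loss in \cite[Thm. 1.23]{Tao09}.

\subsubsection*{Outline of the paper}
Section~\ref{sec:prelim} lists the known results that we use. The double Duhamel estimate is proved in Section~\ref{sec:double} and applied to the linear equation in Section~\ref{sec:linear}. Section~\ref{sec:proof} contains the proofs of Theorem~\ref{main} and Corollary~\ref{entropy}.

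\subsection{Notation}
Throughout, $d\ge5$, and $A\lesssim B$ means $A\le CB$ with $C$ depending only on $d$. Intervals have positive length. We write $L^a_tL^b_x(J)$ for $L^a(J;L^b(\R^d))$ and omit $J$ when it is clear. The indicator function of a set $E$ is $1_E$, and $p'$ is the conjugate exponent of $p$. We fix
\[
q=\frac{2(d+2)}{d},\qquad r=\frac{4d}{2d-3}.
\]
A pair $(a,b)$ is admissible if $2\le a,b\le\infty$ and $\frac2a+\frac db=\frac d2$. The pairs $(q,q)$, $(\frac83,r)$ and $(2,\frac{2d}{d-2})$ are admissible.

\section{Strichartz estimates and the Cauchy theory}\label{sec:prelim}

\subsubsection*{Standard and exotic Strichartz estimates}
For $1\le p\le2$ we have the dispersive estimate
\begin{equation}\label{disp}
\|S(t)g\|_{L^{p'}}\lesssim|t|^{-d(\frac1p-\frac12)}\|g\|_{L^p}.
\end{equation}

\begin{lemma}[Strichartz estimates, \cite{KT}]\label{lem:str}
Let $J$ be an interval, $t_0\in J$, and let $(a,b)$ be admissible. Then
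\begin{gather*}
\|S(t)g\|_{L^a_tL^b_x(\R)}\lesssim\|g\|_{L^2},\qquad
\Big\|\int_JS(-s)F(s)\,ds\Big\|_{L^2}\lesssim\|F\|_{L^{a'}_tL^{b'}_x(J)},\\
\Big\|\int_{t_0}^tS(t-s)F(s)\,ds\Big\|_{L^a_tL^b_x(J)}\lesssim\|F\|_{L^{a'}_tL^{b'}_x(J)}.
\end{gather*}
\end{lemma}

The next statement is the case of \cite[Thm. 1.4]{Foschi} in which both time exponents equal $2$; see also \cite{Vilela}.

\begin{lemma}[Exotic Strichartz estimate, \cite{Foschi,Vilela}]\label{lem:exotic}
Suppose that $2\le b,\tilde b<\infty$ satisfy
\[
\frac1b+\frac1{\tilde b}=1-\frac2d,\qquad
\max\Big\{\frac1b,\frac1{\tilde b}\Big\}<\frac12-\frac1{2d},\qquad
\frac{d-2}{b}<\frac d{\tilde b},\qquad \frac{d-2}{\tilde b}<\frac db.
\]
Then the operator $F\mapsto\int_{t_0}^tS(t-s)F(s)\,ds$ is bounded from $L^2_tL^{\tilde b'}_x(J)$ to $L^2_tL^b_x(J)$, uniformly in $J$ and $t_0\in J$.
\end{lemma}

We take $\frac1b=\frac1r=\frac12-\frac3{4d}$ and $\frac1{\tilde b}=\frac12-\frac5{4d}$. The third condition then reads $(d-2)(2d-3)<d(2d-5)$, that is, $d>3$, and the other conditions are immediate. Hence
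\begin{equation}\label{exotic}
\Big\|\int_{t_0}^tS(t-s)F(s)\,ds\Big\|_{L^2_tL^r_x(J)}\lesssim\|F\|_{L^2_tL^{4d/(2d+5)}_x(J)}.
\end{equation}

\subsubsection*{Strichartz solutions}
Strichartz solutions conserve mass, and two of them which agree at one time agree on their common interval. We need three further facts.

\begin{lemma}[Local theory, \cite{CW}]\label{lem:local}
There is $\delta_0=\delta_0(d)>0$ with the following property. If $t_1\in J$, $g\in L^2$ and $\|S(t-t_1)g\|_{L^q_{t,x}(J)}\le\delta\le\delta_0$, then there is a Strichartz solution $U$ on $J$ with $U(t_1)=g$ and
\[
\sup_{t\in J}\|U(t)-S(t-t_1)g\|_{L^2}\le\delta.
\]
\end{lemma}

Indeed, the contraction argument in $L^q_{t,x}$ bounds the left-hand side by $C\delta^{1+4/d}$, whatever the mass of $g$.

\begin{lemma}[Global theory, \cite{Dod1,Dod2}]\label{lem:dodson}
Let $m<\infty$ if $\mu=1$, and let $m<M(Q)$ if $\mu=-1$. There is $L(m)<\infty$ such that every datum of mass at most $m$ generates a Strichartz solution $U$ on $\R$ with $\|U\|_{L^q_{t,x}(\R)}\le L(m)$.
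\end{lemma}

\begin{lemma}[Stability, \cite{TVZ}, {\cite[\S3.3]{KV}}]\label{lem:stab}
For every $K>0$ there is $\gamma(K)>0$ with the following property. Let $v$ be a Strichartz solution on a compact interval $J$, let $t_1\in J$ and $g\in L^2$, and suppose that
\[
\|v\|_{L^\infty_tL^2_x(J)}+\|v\|_{L^q_{t,x}(J)}+\|g\|_{L^2}\le K,\qquad
\|S(t-t_1)g\|_{L^q_{t,x}(J)}\le\gamma(K).
\]
Then there is a Strichartz solution on $J$ which equals $v(t_1)+g$ at time $t_1$.
\end{lemma}

\section{Modulation estimates and the double Duhamel integral}\label{sec:double}
Fix an even function $\chi\in C_c^\infty(\R;[0,1])$ which equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Put $\chi_0=\chi$ and $\chi_j(\sigma)=\chi(2^{-j}\sigma)-\chi(2^{1-j}\sigma)$ for $j\ge1$. For $v\in L^2(\R\times\R^d)$ we define the usual modulation projections by
\[
S(-t)\,\Pi_jv(t)=\chi_j(-i\pt_t)\big[S(-t)v(t)\big].
\]
By Plancherel's theorem in time, $v=\sum_{j\ge0}\Pi_jv$ in $L^2_{t,x}$, and for every $n\ge0$,
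\begin{equation}\label{orth}
\Big\|\sum_{j\ge n}\Pi_jv\Big\|_{L^2_{t,x}}^2\lesssim\sum_{j\ge n}\|\Pi_jv\|_{L^2_{t,x}}^2\lesssim\|v\|_{L^2_{t,x}}^2.
\end{equation}
We first recall how bounded modulation gives integrability.

\begin{lemma}\label{lem:bern}
For $j\ge0$,
\[
\|\Pi_jv\|_{L^2_tL^{2d/(d-2)}_x}\lesssim2^{j/2}\|\Pi_jv\|_{L^2_{t,x}},\qquad
\|\Pi_jv\|_{L^2_tL^r_x}\lesssim2^{3j/8}\|\Pi_jv\|_{L^2_{t,x}}.
\]
\end{lemma}

\begin{proof}
Fourier inversion in time gives $\Pi_jv(t)=\int_{|\sigma|\le2^{j+1}}e^{it\sigma}S(t)h(\sigma)\,d\sigma$ with $\|h\|_{L^2_\sigma L^2_x}\lesssim\|\Pi_jv\|_{L^2_{t,x}}$. The first bound follows from Minkowski's inequality, the endpoint Strichartz estimate and Cauchy--Schwarz in $\sigma$. The second follows from the first by H\"older's inequality, since $\frac1r=\frac14\cdot\frac12+\frac34\cdot\frac{d-2}{2d}$.
\end{proof}

Let $\psi$ be the convolution kernel of the multiplier $\chi(\sigma)-\chi(2\sigma)$. It is a real Schwartz function of mean zero, so $\eta(t)=\int_{-\infty}^t\psi$ is a real Schwartz function too. For $j\ge1$, the operator $\chi_j(-i\pt_t)$ is convolution with $\frac{d}{dt}[\eta(2^jt)]$. For a function $F$ on $J\times\R^d$, with $J$ compact, set
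\[
Y_jF(t)=\int_J\eta(2^j(t-s))S(-s)F(s)\,ds,\qquad t\in\R.
\]
All such integrals below converge as Bochner integrals in $H^{-d}(\R^d)$, a space which contains $L^p(\R^d)$ for $1\le p\le2$. The following estimate is where the assumption $d\ge5$ is essential.

\begin{lemma}\label{lem:double}
Let $F\in L^2_tL^{2d/(d+5)}_x(J)$, and suppose that $z=\int_JS(-s)F(s)\,ds$ belongs to $L^2(\R^d)$. Then for $j\ge1$,
\[
\|Y_jF\|_{L^2_{t,x}(\R)}\lesssim2^{-j/2}\|z\|_{L^2}+2^{j/4}\|F\|_{L^2_tL^{2d/(d+5)}_x(J)}.
\]
\end{lemma}

\begin{proof}
Write $p=\frac{2d}{d+5}$, so that $1\le p<2$. Assume first that also $F\in L^2_{t,x}(J)$, and put
\[
H(s,s')=\langle S(-s)F(s),S(-s')F(s')\rangle_{L^2},\qquad k(\tau)=\int_\R\eta(t)\eta(t+\tau)\,dt.
\]
Expanding the square, and using $\int_J\int_JH\,ds\,ds'=\|z\|_{L^2}^2$, we find
\begin{equation}\label{identity}
\begin{aligned}
\|Y_jF\|_{L^2_{t,x}}^2&=2^{-j}\int_J\!\int_Jk(2^j(s-s'))H(s,s')\,ds\,ds'\\
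&=2^{-j}k(0)\|z\|_{L^2}^2+2^{-j}\int_J\!\int_J\big[k(2^j(s-s'))-k(0)\big]H(s,s')\,ds\,ds'.
\end{aligned}
\end{equation}
The function $k$ is even and Schwartz, so $|k(\tau)-k(0)|\lesssim\min\{\tau^2,1\}$. Since $d(\frac1p-\frac12)=\frac52$, the dispersive estimate \eqref{disp} gives
\[
|H(s,s')|\lesssim|s-s'|^{-5/2}\|F(s)\|_{L^p}\|F(s')\|_{L^p}.
\]
By Young's inequality in time, the last term of \eqref{identity} is bounded by a constant times
\[
2^{-j}\int_\R\min\{2^{2j}\tau^2,1\}\,|\tau|^{-5/2}\,d\tau\;\|F\|_{L^2_tL^p_x}^2\lesssim2^{j/2}\|F\|_{L^2_tL^p_x}^2.
\]
This proves the lemma under the extra assumption.

In general, apply this case to $e^{\nu\Delta}F\in L^2_{t,x}(J)$ with $\nu>0$. The operator $e^{\nu\Delta}$ commutes with $S(t)$ and is a contraction on $L^2$ and on $L^p$. Hence $\|e^{\nu\Delta}Y_jF\|_{L^2_{t,x}}$ obeys the asserted bound uniformly in $\nu$. We conclude by monotone convergence on the Fourier side as $\nu\downarrow0$.
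\end{proof}

When $F$ is part of the forcing term of a bounded $L^2$ solution, the hypothesis on $z$ holds automatically. From now on, a function on $J\times\R^d$ is extended by zero before $\Pi_j$ is applied.

\begin{corollary}\label{cor:mod}
Let $J$ be compact and let $w:J\to L^2(\R^d)$ be weakly continuous. Suppose that $(i\pt_t+\Delta)w=F_1+F_2+G$ in the sense of distributions, and that the norms on the right-hand side below are finite. Then for $j\ge1$,
\[
\|\Pi_jw\|_{L^2_{t,x}}\lesssim2^{-j/2}\Big(\|w\|_{L^\infty_tL^2_x}+\|G\|_{L^1_tL^2_x}+\|F_1\|_{L^2_tL^{2d/(d+2)}_x}\Big)+2^{j/4}\|F_2\|_{L^2_tL^{2d/(d+5)}_x}.
\]
\end{corollary}

\begin{proof}
We may take $J=[0,T]$. Denote the expression in parentheses by $R$. Weak continuity gives $\|w(t)\|_{L^2}\le R$ for every $t\in J$. The function $\phi(t)=S(-t)w(t)$ is absolutely continuous with values in $H^{-d}$, and $\phi'(t)=-iS(-t)(F_1+F_2+G)(t)$. An integration by parts yields
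\begin{equation}\label{parts}
S(-t)\Pi_jw(t)=\eta(2^jt)\phi(0)-\eta(2^j(t-T))\phi(T)-iY_j(F_1+F_2+G)(t).
\end{equation}
The two boundary terms have $L^2_{t,x}$-norm $\lesssim2^{-j/2}R$. The same holds for $Y_jG$, by Minkowski's inequality. For each fixed $t$, the dual endpoint Strichartz estimate gives
\[
\|Y_jF_1(t)\|_{L^2}^2\lesssim\int_J\eta(2^j(t-s))^2\,\|F_1(s)\|_{L^{2d/(d+2)}}^2\,ds,
\]
and integrating in $t$ we get $\|Y_jF_1\|_{L^2_{t,x}}\lesssim2^{-j/2}R$. Finally,
\[
z:=\int_JS(-s)F_2(s)\,ds=i\big(\phi(T)-\phi(0)\big)-\int_JS(-s)(F_1+G)(s)\,ds.
\]
Thus $\|z\|_{L^2}\lesssim R$ by Lemma~\ref{lem:str}, and Lemma~\ref{lem:double} bounds $Y_jF_2$.
\end{proof}

\section{Uniqueness for the linear equation}\label{sec:linear}
We now show that a small potential in $L^\infty_tL^{d/2}_x$ forces additional integrability.

\begin{proposition}\label{prop:reg}
There is $\vare_1=\vare_1(d)\in(0,1)$ with the following property. Let $J$ be compact, let $w:J\to L^2(\R^d)$ be weakly continuous, and suppose that
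\[
(i\pt_t+\Delta)w=F+G,\qquad |F|\le V|w|,\qquad G\in L^1_tL^2_x(J),
\]
where $V\ge0$ and $\|V\|_{L^\infty_tL^{d/2}_x(J)}\le\vare_1$. Then $w\in L^2_tL^r_x(J)$.
\end{proposition}

\begin{proof}
The function $w$ is bounded in $L^2_x$, so $1_{\{V\le1\}}F\in L^1_tL^2_x(J)$. Moving this term into $G$, we may assume that $F=0$ where $V\le1$. Set
\[
R=\|w\|_{L^\infty_tL^2_x}+\|w\|_{L^2_{t,x}}+\|G\|_{L^1_tL^2_x}.
\]
For $i,j,n\ge0$ define $E_i=\{(t,x)\in J\times\R^d:2^i<V(t,x)\le2^{i+1}\}$ and
\[
a_i=\|1_{E_i}w\|_{L^2_{t,x}},\qquad b_j=\|\Pi_jw\|_{L^2_{t,x}},\qquad
A_n=\Big(\sum_{i\ge n}a_i^2\Big)^{1/2},\qquad B_n=\Big(\sum_{j\ge n}b_j^2\Big)^{1/2}.
\]
Note that $A_n=\|1_{\{V>2^n\}}w\|_{L^2_{t,x}}\le R$, and that $B_n\lesssim R$ by \eqref{orth}. For almost every $t$, Chebyshev's inequality gives
\begin{equation}\label{cheb}
|\{x:V(t,x)>2^i\}|\le(\vare_12^{-i})^{d/2}.
\end{equation}

We first bound $A_n$ in terms of the $B_j$. Split $w=\sum_{j<n}\Pi_jw+\sum_{j\ge n}\Pi_jw$. For $j<n$, H\"older's inequality, \eqref{cheb} and Lemma~\ref{lem:bern} give
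\[
\|1_{\{V>2^n\}}\Pi_jw\|_{L^2_{t,x}}\le2^{-n/2}\|\Pi_jw\|_{L^2_tL^{2d/(d-2)}_x}\lesssim2^{-(n-j)/2}b_j.
\]
The sum over $j\ge n$ is controlled by \eqref{orth}. Therefore
\begin{equation}\label{AB}
A_n\lesssim\sum_{j=0}^n2^{-(n-j)/2}B_j.
\end{equation}

Next we bound $B_n$ in terms of the $A_i$. On $E_i$ we have $|F|\le2^{i+1}|w|$. By H\"older's inequality and \eqref{cheb},
\[
\|1_{E_i}F\|_{L^2_tL^{2d/(d+2)}_x}\le2\vare_1^{1/2}2^{i/2}a_i,\qquad
\|1_{E_i}F\|_{L^2_tL^{2d/(d+5)}_x}\le2\vare_1^{5/4}2^{-i/4}a_i.
\]
Given $j\ge1$, apply Corollary~\ref{cor:mod} with $F_1=\sum_{i\le j}1_{E_i}F$ and $F_2=\sum_{i>j}1_{E_i}F$. This gives
\begin{equation}\label{bj}
b_j\lesssim2^{-j/2}R+\vare_1^{1/2}\sum_{i\le j}2^{-(j-i)/2}a_i+\vare_1^{1/2}\sum_{i>j}2^{-(i-j)/4}a_i.
\end{equation}
Let $n\ge1$ and take the $\ell^2$-norm of \eqref{bj} over $j\ge n$. By Young's inequality for sequences, the terms with $i\ge n$ contribute $\lesssim\vare_1^{1/2}A_n$. A term with $i<n$ contributes $\lesssim\vare_1^{1/2}2^{-(n-i)/2}a_i$. Hence
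\begin{equation}\label{BA}
B_n\lesssim2^{-n/2}R+\vare_1^{1/2}\sum_{i=0}^n2^{-(n-i)/2}A_i.
\end{equation}
This also holds for $n=0$, since $B_0\lesssim R$.

For $N\ge0$, consider the finite quantity $X_N=\max_{n\le N}2^{2n/5}B_n$. As $\frac25<\frac12$, \eqref{AB} shows that $A_i\lesssim2^{-2i/5}X_N$ for $i\le N$. Inserting this into \eqref{BA}, we obtain
\[
X_N\lesssim R+\vare_1^{1/2}X_N,
\]
with a constant independent of $N$. If $\vare_1$ is small enough, it follows that $b_j\le B_j\lesssim2^{-2j/5}R$ for every $j$. By Lemma~\ref{lem:bern},
\[
\sum_{j\ge0}\|\Pi_jw\|_{L^2_tL^r_x}\lesssim\sum_{j\ge0}2^{(\frac38-\frac25)j}R<\infty,
\]
and so $w\in L^2_tL^r_x(J)$.
\end{proof}

Once this norm is known to be finite, it can be absorbed in Duhamel's formula.

\begin{proposition}\label{prop:uniq}
There is $\vare_0=\vare_0(d)>0$ with the following property. Let $J$ be compact and let $w:J\to L^2(\R^d)$ be weakly continuous. Suppose that $F=(i\pt_t+\Delta)w$ is a function satisfying $|F|\le(V_1+V_2)|w|$, where $V_1,V_2\ge0$ and
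\[
\|V_1\|_{L^\infty_tL^{d/2}_x(J)}\le\vare_0,\qquad V_2\in L^\infty_{t,x}(J)\cap L^\infty_tL^{2d/3}_x(J).
\]
If $w(t_0)=0$ for some $t_0\in J$, then $w=0$ on $J$.
\end{proposition}

\begin{proof}
Write $F=F_1+F_2$ with $|F_k|\le V_k|w|$, by taking $F_k=V_kF/(V_1+V_2)$ where $V_1+V_2>0$ and $F_k=0$ elsewhere. Then $F_2\in L^1_tL^2_x(J)$. If $\vare_0\le\vare_1$, Proposition~\ref{prop:reg} shows that $w\in L^2_tL^r_x(J)$.

Let $J'\subset J$ be an interval of length at most $\ell$ which contains $t_0$. On $J'$ we have
\[
w(t)=-i\int_{t_0}^tS(t-s)(F_1+F_2)(s)\,ds.
\]
We estimate the contribution of $F_1$ by \eqref{exotic}, and that of $F_2$ by H\"older's inequality in time and Lemma~\ref{lem:str} with the pair $(\frac83,r)$. Since $\frac{2d+5}{4d}=\frac2d+\frac1r$ and $\frac1{r'}=\frac3{2d}+\frac1r$, we get
\begin{align*}
\|w\|_{L^2_tL^r_x(J')}&\lesssim\|F_1\|_{L^2_tL^{4d/(2d+5)}_x(J')}+\ell^{1/8}\|F_2\|_{L^{8/5}_tL^{r'}_x(J')}\\
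&\lesssim\Big(\vare_0+\ell^{1/4}\|V_2\|_{L^\infty_tL^{2d/3}_x(J)}\Big)\|w\|_{L^2_tL^r_x(J')}.
\end{align*}
Choose $\vare_0$ small depending on $d$, and then $\ell$ small depending on $V_2$. Then $w=0$ almost everywhere on $J'$, and by weak continuity $w(t)=0$ for every $t\in J'$. The length $\ell$ does not depend on $t_0$, so finitely many repetitions cover $J$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}
All three parts of the theorem follow from one criterion, which holds for either sign of $\mu$ and contains no smallness assumption.

\begin{proposition}\label{prop:baire}
Let $u$ be a finite-mass solution on a compact interval $J$. Suppose that for every $a\in J$ there is a Strichartz solution $U_a$ on all of $J$ with $U_a(a)=u(a)$. Then $u$ is a Strichartz solution on $J$.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the set of times in $J$ which have no neighborhood in $J$ on which $u$ is a Strichartz solution. This set is closed, and by compactness it suffices to show that it is empty. Suppose that it is not.

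We first observe that
\begin{equation}\label{nearest}
u(t)=U_a(t)\qquad\text{whenever $t\in J$ and $a$ is a point of $\Sigma$ nearest to $t$.}
\end{equation}
This is trivial if $t\in\Sigma$. Otherwise $u$ is a Strichartz solution on the interval between $t$ and $a$, with $t$ included and $a$ excluded. By uniqueness of Strichartz solutions, $u=U_t$ there. Both functions are continuous in $\mathcal D'$, so $U_t(a)=u(a)=U_a(a)$. Hence $U_t=U_a$, which proves \eqref{nearest}.

Let $C_0$ be a constant such that $\|S(t)h\|_{L^q_{t,x}(\R)}\le C_0\|h\|_{L^2}$. Fix $\delta>0$ with
\[
(C_0+1)\delta\le\delta_0,\qquad 4\big((C_0+3)\delta\big)^{4/d}\le\vare_0,
\]
where $\delta_0$ and $\vare_0$ come from Lemma~\ref{lem:local} and Proposition~\ref{prop:uniq}. Let $(g_n)\subset C_c^\infty(\R^d)$ be dense in $L^2$, and put
\[
\Sigma_n=\{a\in\Sigma:\|u(a)-g_n\|_{L^2}\le\delta\}.
\]
These sets cover $\Sigma$, because $u$ has finite mass at each time. They are closed, because $u$ is continuous in $\mathcal D'$ and the $L^2$-norm is lower semicontinuous under convergence in $\mathcal D'$. By Baire's theorem, one of them has an interior point $t_*$ relative to $\Sigma$. Thus there are $g\in C_c^\infty(\R^d)$ and $\rho>0$ such that
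\[
\|u(a)-g\|_{L^2}\le\delta\qquad\text{for all $a\in\Sigma$ with $|a-t_*|\le2\rho$.}
\]
Decreasing $\rho$, we may also assume that
\[
\|S(t)g\|_{L^q_{t,x}([-\rho,\rho])}\le\delta,\qquad\sup_{|t|\le\rho}\|S(t)g-g\|_{L^2}\le\delta.
\]

Let $a\in\Sigma$ with $|a-t_*|\le2\rho$. Then $\|S(t-a)u(a)\|_{L^q_{t,x}([a-\rho,a+\rho])}\le(C_0+1)\delta$. By Lemma~\ref{lem:local} and uniqueness of Strichartz solutions, for $t\in J$ with $|t-a|\le\rho$ we have
\begin{equation}\label{close}
\begin{aligned}
\|U_a(t)-g\|_{L^2}&\le\|U_a(t)-S(t-a)u(a)\|_{L^2}+\|u(a)-g\|_{L^2}+\|S(t-a)g-g\|_{L^2}\\
&\le(C_0+3)\delta.
\end{aligned}
\end{equation}
Set $J_*=J\cap[t_*-\rho,t_*+\rho]$ and $U=U_{t_*}$. If $t\in J_*$, a point $a\in\Sigma$ nearest to $t$ satisfies $|t-a|\le\rho$ and $|a-t_*|\le2\rho$. So \eqref{nearest} and \eqref{close} give
\begin{equation}\label{osc}
\|u(t)-g\|_{L^2}\le(C_0+3)\delta,\qquad\|U(t)-g\|_{L^2}\le(C_0+3)\delta\qquad\text{for all }t\in J_*.
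\end{equation}

In particular, $w=u-U$ is bounded in $L^2$ on $J_*$. Being continuous in $\mathcal D'$, it is weakly continuous in $L^2$. Moreover $w(t_*)=0$. Since $4/d\le1$,
\[
|(i\pt_t+\Delta)w|\le2\big(|u|^{4/d}+|U|^{4/d}\big)|w|\le(V_1+V_2)|w|,
\]
where
\[
V_1=2|u-g|^{4/d}+2|U-g|^{4/d},\qquad V_2=4|g|^{4/d}.
\]
By \eqref{osc} and the choice of $\delta$, we have $\|V_1\|_{L^\infty_tL^{d/2}_x(J_*)}\le\vare_0$. The function $V_2$ is bounded and compactly supported in $x$. Proposition~\ref{prop:uniq} now gives $u=U$ on $J_*$, which contradicts $t_*\in\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In cases (i) and (ii), Lemma~\ref{lem:dodson} shows that each $u(a)$ generates a global Strichartz solution. Proposition~\ref{prop:baire} therefore applies on every compact subinterval of $I$.

For (iii), put $g=u(t_0)$. By \eqref{defect}, $u$ is bounded in $L^2$ near $t_0$, so $u(t)\rightharpoonup g$ weakly in $L^2$ as $t\to t_0$. Consequently
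\[
M(u(t)-g)=M(u(t))-M(g)+o(1)\qquad\text{as }t\to t_0.
\]
Using \eqref{defect} again, we find $m<M(Q)$ and a compact interval $J$, which is a neighborhood of $t_0$ in $I$, such that $M(u(a)-g)\le m$ for all $a\in J$. Set $K=m^{1/2}+L(m)+\|g\|_{L^2}$. Shrinking $J$, we may assume that
\[
\|S(t)g\|_{L^q_{t,x}([-|J|,|J|])}\le\gamma(K).
\]
Let $a\in J$. By Lemma~\ref{lem:dodson}, there is a global Strichartz solution $v$ with $v(a)=u(a)-g$ and $\|v\|_{L^q_{t,x}(\R)}\le L(m)$. Lemma~\ref{lem:stab}, applied with $t_1=a$, gives a Strichartz solution on all of $J$ which equals $v(a)+g=u(a)$ at time $a$. By Proposition~\ref{prop:baire}, $u$ is a Strichartz solution on $J$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{entropy}]
The semi-Strichartz solution of \cite[Thm. 1.18]{Tao09} is a weak solution on $[0,\infty)$ with datum $u_0$ and non-increasing mass. Any solution with non-increasing mass satisfies \eqref{right}, so existence holds.

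Let $u$ and $v$ be finite-mass solutions with datum $u_0$ which both satisfy \eqref{right}. Suppose that they differ, and let $t_0$ be the infimum of the times at which they do. Then $u(t_0)=v(t_0)$, either by the initial condition or by continuity in $\mathcal D'$. By Theorem~\ref{main}(iii) with $I=[t_0,\infty)$, both are Strichartz solutions on a right neighborhood of $t_0$. They therefore agree on that neighborhood, contrary to the definition of $t_0$.

Finally, suppose that this solution is not a Strichartz solution near some time $t_0$. Then \eqref{defect} fails at $t_0$. Since the mass is non-increasing, this means that $t_0>0$ and
\[
\lim_{t\uparrow t_0}M(u(t))\ge M(u(t_0))+M(Q).
\]
There can be at most $M(u_0)/M(Q)$ such times.
\end{proof}

\end{document}
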